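# Infinite order phase transitions in scale-free spatial networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a spatial preferential attachment network that is not robust, the giant component appears at a positive critical intensity $\lambda_c$. For the age-based version of the model we show that its density is $O((\lambda-\lambda_c)^K)$ for every $K$, so that the phase transition has infinite order. We prove this in two regimes. The first consists of networks with power law exponent $\tau\le3$ that are non-robust only because of their geometry. In dimension one it contains the interior of the parameter region in which Jacob and Mörters left robustness undecided. The second consists of all sufficiently spread-out networks with $\tau>3$ in dimensions $d\ge2$. These networks have clustering and their critical points are unknown, so the methods used for non-spatial growing networks are not available. We derive the infinite order from scale invariance, by showing that shortest paths stay short near criticality.

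*MSc Classification:* Primary 05C80, Secondary 60K35, 82B43.

*Keywords:* Spatial network, preferential attachment, age-dependent random connection model, giant component, robustness, infinite order phase transition, BK inequality.

## 1. Motivation

A network is robust if it keeps a giant component however many of its vertices fail at random. Jacob and Mörters [19] discovered that, for preferential attachment networks in space, robustness depends on the clustering as well as on the power law exponent $\tau$. If connection probabilities decay like the distance to the power $-\delta d$, they proved robustness for $\tau<2+1/\delta$ and conjectured that it fails for $\tau>2+1/\delta$. Gracar, Lüchtrath and Mörters [15] confirmed this for the age-based version of the model, and Gracar and Mönch [16] recently did so for the original one. In the non-robust phase the giant component therefore disappears at a positive threshold. This paper is about the way in which it disappears.

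There are two conflicting precedents. In spatial percolation the density of the infinite cluster grows at least linearly above the threshold. This holds for lattices [1] and for large classes of marked random connection models [7]. In growing networks without geometry the density vanishes faster than any power of the distance to the threshold. This *infinite order* transition was found by Callaway et al. [8] and Dorogovtsev, Mendes and Samukhin [10]. It was proved for uniformly grown graphs by Durrett [12], Bollobás, Janson and Riordan [6] and Riordan [23], and for preferential attachment by Eckhoff, Mörters and Ortgiese [13]. These proofs use locally tree-like graphs whose critical point is determined by an explicit linear problem.

A spatial preferential attachment network has short cycles at every scale, and no formula for its critical point is known. For slowly decaying connection probabilities there are continuity results due to Mönch [20]. To our knowledge the order of the transition at a positive threshold has not been determined for any such network with a continuous transition.

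We show that the transition has infinite order, without locating the critical point. A small change of the intensity has little effect on a path with few vertices, so it suffices to show that near-critical connections can be made by short paths. We prove this by a large deviation estimate across the time scales of the network.

## 2. The age-based spatial preferential attachment model

Fix $d\ge1$, $\gamma\in(0,1)$ and $\lambda>0$. A *profile function* is a nonincreasing function $\varphi\colon[0,\infty)\to(0,1)$ such that, for some $\delta>1$ and $C<\infty$,
$$\int_{\mathbb R^d}\varphi(|x|^d)\,dx=1\qquad\text{and}\qquad\varphi(r)\le Cr^{-\delta}.\tag{1}$$
The vertices form a Poisson process of intensity $\lambda$ on $\mathbb T\times(0,\infty)$, where $\mathbb T$ is the $d$-dimensional unit torus with metric $\mathrm d$. The vertex $\mathbf x=(x,s)$ has position $x$ and birth time $s$. When $(y,t)$ is born, it is joined to each older vertex $(x,s)$ independently with probability
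$$\varphi\Big(\frac{t\,\mathrm d(x,y)^d}{(t/s)^\gamma}\Big).\tag{2}$$
We write $G_t$ for the graph at time $t$ and $C_t$ for its largest component. In [19] the denominator in (2) is a function of the current indegree of $(x,s)$. Gracar, Grauer, Lüchtrath and Mörters [14] replaced it by its order of magnitude $(t/s)^\gamma$. After a linear time change, their edge density parameter is our $\lambda$.

It is shown in [14] that this network is scale-free with $\tau=1+1/\gamma$ and has a positive average clustering coefficient. It converges locally to the *age-dependent random connection model* $G^\infty$, which is the graph defined by (2) on $\mathbb R^d\times(0,1]$. Let $\theta(\lambda)$ be the probability that a vertex added to $G^\infty$, with uniform birth time, lies in an infinite component. The law of large numbers of [14], applied to vertices in small components as in [19, Section 4.2], gives
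$$\lim_{t\to\infty}\mathbb P\big(|C_t|>(\lambda\theta(\lambda)+\varepsilon)t\big)=0\qquad\text{for all }\varepsilon>0.\tag{3}$$

## 3. Statement of the main results

The network has a *giant component* if $\mathbb P(|C_t|\ge ct)\to1$ for some $c>0$. Let $\lambda_c$ be the infimum of the intensities for which this holds. Vertex percolation with retention probability $p$ replaces $\lambda$ by $p\lambda$, so robustness means $\lambda_c=0$.

**Theorem 1.** *Suppose that one of the following holds.*

*(a) There is $c>0$ with $\varphi(r)\ge cr^{-\delta}$ for $r\ge1$, and*
$$\frac12\le\gamma<\frac{\delta}{1+\delta},\qquad\delta(1-\gamma)<\frac12+\frac1{2d}.$$

*(b) $d\ge2$, $\gamma<\frac12$, and $\varphi(r)=\varphi_0(r/L)/L$, where $\varphi_0$ is any profile function and $L\ge L_0(d,\gamma,\varphi_0)$.*

*Then $0<\lambda_c<\infty$, we have $\theta(\lambda)>0$ if and only if $\lambda>\lambda_c$, and for every $K>0$,*
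$$\theta(\lambda)=O\big((\lambda-\lambda_c)^K\big)\qquad\text{as }\lambda\downarrow\lambda_c.$$
*By (3), the same bound holds for the asymptotic density of the giant component.*

**Remark 2.** Case (a) involves no large or small parameter. For $d=1$ its conditions read $\gamma\ge\frac12$ and $\frac{\delta-1}{\delta}<\gamma<\frac\delta{\delta+1}$, which covers the interior of the gap between the phases found in [19, Theorem 1]. Non-spatial networks with these exponents are robust, so this transition has no mean-field counterpart. In case (b) the parameter $L$ stays fixed as $\lambda\downarrow\lambda_c$, and the clustering coefficient is positive.

**Remark 3.** By analogy with [13, 23] we expect $-\log\theta(\lambda)$ to be of order $(\lambda-\lambda_c)^{-1/2}$. We do not prove this. We also do not treat the remaining parameters, or the degree-based rule of [19]. Theorem 4 below gives a general criterion for infinite order, and (a) and (b) are used only to verify it.

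## 4. The limit model and proof strategies

### Scale invariance and connection functions

Let $G$ be the graph on a Poisson process of intensity $\lambda$ in $\mathbb R^d\times(0,\infty)$ in which $\mathbf x=(x,s)$ and $\mathbf y=(y,t)$ are joined independently with probability
$$J(\mathbf x,\mathbf y)=\varphi\big(g(s,t)|x-y|^d\big),\qquad g(s,t)=(s\wedge t)^\gamma(s\vee t)^{1-\gamma}.$$
Note that $\int J\,dx=1/g(s,t)$. Write $G[a,b]$ for the subgraph of vertices born in $[a,b]$, so that $G^\infty=G[0,1]$. The law of $G$ is invariant under translations and under the *scalings* $(x,t)\mapsto(c^{-1/d}x,ct)$.

For two added vertices, let $P_{a,b}(\mathbf x,\mathbf y)$ be the probability that they are connected by a path whose inner vertices belong to $G[a,b]$. Put
$$q_{a,b}(s,t)=\int P_{a,b}\big((x,s),(0,t)\big)\,dx,\qquad q_T(t)=q_{1,T}(1,t),$$
where $T=\infty$ is allowed. A superscript indicates the intensity when necessary. The function $q_{a,b}$ is symmetric and nonincreasing in each argument, and
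$$q_{ca,cb}(cs,ct)=c^{-1}q_{a,b}(s,t).\tag{4}$$

### A criterion for infinite order

**Theorem 4.** *Suppose that (1) holds with a value of $\delta$ for which*
$$\rho:=\delta\min\{\tfrac12,1-\gamma\}\in\big(\tfrac12,\tfrac12+\tfrac1{2d}\big),\tag{5}$$
*and that $\lambda_0>0$ satisfies*
$$\int_1^\infty q^{\lambda_0}_\infty(t)\,t^{-\rho}\,dt<\infty.\tag{6}$$
*Then $\theta(\lambda)=O((\lambda-\lambda_0)^K)$ as $\lambda\downarrow\lambda_0$, for every $K>0$.*

**Proposition 5.** *In both cases of Theorem 1 we have $0<\lambda_c<\infty$, and the hypotheses of Theorem 4 hold with $\lambda_0=\lambda_c$.*

These two statements imply Theorem 1. Indeed, they give $\theta(\lambda_c)=0$ by monotonicity, and (3) gives $\theta(\lambda)>0$ for $\lambda>\lambda_c$.

### 4.1. Infinite order: strategy of proof

We show by induction on $T$ that $q_T^\lambda\le(1+\eta)q^{\lambda_0}_T$ for all $T\le(\lambda-\lambda_0)^{-K}$. A path with $o(1/(\lambda-\lambda_0))$ vertices is likely to survive a thinning from intensity $\lambda$ to $\lambda_0$. It is therefore enough to bound the length of geodesics, that is shortest paths, by a very small power of $T$.

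We cut a geodesic at the vertices that set a new record for age, as in the skeleton decomposition of [15]. A long geodesic contains many *slow* steps between records, meaning steps with more than $\ell$ edges. By scale invariance and the induction hypothesis, a single step is rarely slow if $\ell$ is large.

The difficulty is to multiply these small probabilities. Being slow is not a monotone event, so the BK inequality, introduced to this subject in [19], does not apply to it. We therefore assign a spatial domain to each step. Leaving the domain is a monotone event, and the BK inequality applies. Steps that stay in their domains are independent if their scales differ by a fixed factor. It is essential that this factor can be chosen before $\ell$.

### 4.2. The critical bound: strategy of proof

In both cases we show that, if the components formed by young vertices were too large, older vertices would merge them into a giant component, even at a slightly smaller intensity.

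In case (a) the merging follows the renormalisation of Newman and Schulman [21]. The passage to a moment bound is modelled on Hutchcroft's treatment of long-range percolation [18]. We finish with an inequality of Simon–Lieb type, compare [11].

In case (b) we show that a weighted susceptibility cannot much exceed its mean-field critical value. This is a spatial version of the observation in [8, 10] that the susceptibility of a growing graph is finite at criticality. The comparison is in the spirit of Penrose's spread-out limit [22].

### Summary of standard notation

The constants $c,C\in(0,\infty)$ may change from line to line. The ball with centre $x$ and radius $a$ is $B(x,a)$. A subgraph is contained in $\Omega\subset\mathbb R^d$ if the positions of its vertices are. An edge *crosses* $\Omega$ if exactly one endvertex has its position in $\Omega$. Expected sums over vertices are computed with Mecke's formula, and "BK" refers to Lemma 16.

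Under (5) we put $\alpha=d(2\rho-1)\in(0,1)$. For $\zeta\in(0,1]$, an edge between $(x,s)$ and $(y,t)$, $s\le t$, is *$\zeta$-long* if $|x-y|>\zeta s^{-1/d}$, and *$\zeta$-short* otherwise. We have $g(s,t)^{-\delta}\le s^{\rho-\delta}t^{-\rho}$ and $2\rho\le\delta$. Hence, for $\zeta$-long edges,
$$J(\mathbf x,\mathbf y)\le C\,\frac{(s|x-y|^d)^{2\rho-\delta}}{(st)^{\rho}|x-y|^{2\rho d}}\le C\zeta^{-d\delta}(st)^{-\rho}|x-y|^{-d-\alpha}.\tag{7}$$

## 5. Proof of infinite order

In this section we prove Theorem 4. Let $\lambda\in(\lambda_0,\lambda_0+1]$ and
$$q_*=q_\infty^{\lambda_0},\qquad\hat q(t)=16\cdot9^d\,q_*(1\vee t/2).$$
By (6), monotonicity and Lemma 17, we have $\int_1^\infty\hat q(t)t^{-\rho}dt<\infty$ and $\hat q(t)\le Ct^{\rho-1}$ for $t\ge1$. For $\eta\in(0,1]$, our induction hypothesis is
$$q^\lambda_T(t)\le(1+\eta)\,q_T^{\lambda_0}(t)\qquad\text{for all }1\le t\le T\le T_0.\tag{H}$$
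It holds for $T_0=1$. No constant in this section depends on $\lambda$, $T_0$ or $T$.

**Lemma 6.** *There is $\kappa\in(0,1]$, independent of $\eta$, such that (H) implies $q_T(t)\le\hat q(t)$ for all $1\le t\le T\le(1+\kappa)T_0$.*

*Proof.* We may assume $a=T/T_0\in(1,1+\kappa]$. For $s\in[1,a]$ and $t\in[1,T]$, Lemma 17, (4) and (H) give
$$q_{a,T}(s,t)\le4\cdot9^d\,q_{a,T}(a,a\vee t)\le4\cdot9^d\,q_{T_0}(1\vee t/a)\le\tfrac12\hat q(t).$$
Cut a path at its vertices born in $[1,a)$. By BK, $q_T(t)\le\frac12\hat q(t)\sum_{n\ge0}(\frac12\lambda\kappa\hat q(1))^n$. Now take $\kappa$ small. ∎

In Sections 5.1 and 5.2 we assume (H) and let $T\le(1+\kappa)T_0$.

### 5.1. A single step

Add the vertices $\mathbf x=(x,1)$ and $\mathbf x'=(x',r)$, $1\le r\le T$, to $G[1,T]$. Their *backbone* $\mathcal B$ is the union of all self-avoiding paths between them. It is empty if they are not connected. Let $D$ be their graph distance, and $D^\Omega$ their distance using only paths contained in $\Omega$. Let $\mu$ be the sum of the unit masses at $1$ and $r$, and define a measure of bounded total mass on $[1,\infty)$ by
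$$\sigma(dt)=\mu(dt)+\hat q(t)t^{-\rho}dt.$$

**Lemma 7.** *(a) For $a\ge1$ we have $\int\mathbb P(\mathcal B\not\subset B(x,a))\,dx'\le Ca^{-\alpha/2}$.*

*(b) Let $B$ be a ball of radius $a\le R'$ and let $b\ge1$. Let $E$ be the event that some edge of $\mathcal B$ crosses $B$ and has an endvertex born at time $b$ or later. Then*
$$\iint\mathbb P(E)\,dx\,dx'\le C_{R'}\big(a^{d-\alpha}\sigma[b,\infty)\big)^{1/(1+d\delta)}.$$

*Proof.* An inner vertex $(u,t)$ of $\mathcal B$ has disjoint connections to $\mathbf x$ and $\mathbf x'$. Integrating the probability of either connection over $x$, respectively $x'$, gives at most $\hat q(t)$. The two endvertices contribute at most $\hat q(1)\,du\,\mu(dt)$. So for $F\ge0$, by BK,
$$\iint\mathbb E\sum_{\mathbf u\in\mathcal B}F(\mathbf u)\,dx\,dx'\le C\int F(u,t)\,du\,\big(\mu(dt)+t^{2\rho-2}dt\big).\tag{8}$$
The same argument and (7) show that, summing over the $\zeta$-long edges of $\mathcal B$,
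$$\iint\mathbb E\sum_{(\mathbf u,\mathbf w)}F(\mathbf u,\mathbf w)\,dx\,dx'\le C\zeta^{-d\delta}\int\frac{F((u,s),(w,t))}{|u-w|^{d+\alpha}}\,du\,dw\,\sigma(ds)\,\sigma(dt).\tag{9}$$

(a) The function $\psi(a)=a\wedge a^{\alpha/2}$ is increasing and subadditive. Let $\mathcal L$ be the sum of $2t^{-1/d}$ over the vertices $(u,t)$ of $\mathcal B$, plus the sum of $\psi(|u-w|)$ over its $1$-long edges. A vertex lies on at most two edges of a self-avoiding path, so $\mathcal B\not\subset B(x,a)$ implies $\mathcal L\ge\psi(a)$.

Apply (8) and (9) with an extra factor $1\{u\in[0,1]^d\}$ and use translation invariance. This gives $\int\mathbb E\mathcal L\,dx'\le C$, because $\int_1^\infty t^{2\rho-2-1/d}dt$ and $\int\psi(|u|)|u|^{-d-\alpha}du$ are finite by (5). Markov's inequality proves (a).

(b) If a $\zeta$-short edge crosses $B$, its older endvertex $(u,t)$ is within distance $\zeta t^{-1/d}$ of $\partial B$. By (8) such edges contribute at most $C_{R'}\zeta$. Since $\alpha<1$, we have $\int_B\int_{B^c}|u-w|^{-d-\alpha}\,dw\,du=Ca^{d-\alpha}$. By (9) the $\zeta$-long edges therefore contribute at most $C\zeta^{-d\delta}a^{d-\alpha}\sigma[b,\infty)$. Optimise over $\zeta\in(0,1]$. ∎

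Let $R\ge2$, $R'\ge4R$, $M>R$ and $U=B(0,2R)$. An *$(R,R',M)$-domain* is obtained from $B(0,R')$ by removing finitely many balls $B_0,B_1,\dots$, where $B_k$ has radius at most $R'M^{-1/d}(1+1/R)^{-k/d}$. The centres of the removed balls are arbitrary.

**Lemma 8.** *The following hold uniformly over $(R,R',M)$-domains $\Omega$, over $r\le R$ and over $\eta\le1$.*

*(a) Given $R$, the integral $\iint_{U^2}\mathbb P(\mathcal B\not\subset\Omega)\,dx\,dx'$ can be made arbitrarily small by choosing first $R'$ and then $M$ large.*

*(b) Given $R,R',M$ and $\varepsilon'>0$, there is $C'$ such that, for all $\ell$,*
$$\iint_{U^2}\mathbb P(\ell<D^\Omega<\infty)\,dx\,dx'\le\varepsilon'+C'\iint_{U^2}\mathbb P(\ell<D<\infty)\,dx\,dx'.$$

*Proof.* (a) If $\mathcal B\not\subset\Omega$, then $\mathcal B\not\subset B(x,R'/2)$, or $x$ lies in a removed ball, or an edge of $\mathcal B$ crosses a removed ball. The bounds on the radii decay geometrically. By Lemma 7 the integral is therefore at most $C_RR'^{-\alpha/2}+C_{R,R'}M^{-c}$.

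(b) For $b>2R'$ let $\mathcal W=B(0,b)\times[1,b]$. Let $E$ be the event that some edge of $\mathcal B$ crosses $\Omega$ and has an endvertex outside $\mathcal W$. An edge crossing $\Omega$ crosses one of the balls that define $\Omega$. So Lemma 7 gives
$$\iint_{U^2}\mathbb P(E)\,dx\,dx'\le C_{R,R'}\big(b^{-\alpha/2}+\sigma[b,\infty)^{c}\big),$$
which is at most $\varepsilon'/2$ for large $b$. Next choose $n$ such that $\mathcal W$ contains more than $n$ Poisson points with probability at most $\varepsilon'/(2|U|^2)$.

Suppose that $\ell<D^\Omega<\infty$ and $E$ fails. Delete all edges that cross $\Omega$ and have both endvertices in $\mathcal W$. Every remaining self-avoiding path from $\mathbf x$ to $\mathbf x'$ is then contained in $\Omega$, so the modified graph satisfies $\ell<D<\infty$.

Given the vertices, the modified graph is independent of the edges subject to deletion. If $\mathcal W$ contains at most $n$ Poisson points, these edges are all absent with conditional probability at least $(1-\varphi(0))^{(n+2)^2}$. This proves (b) with $C'=(1-\varphi(0))^{-(n+2)^2}$. ∎

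**Lemma 9.** *There are functions $\omega_\ell\le q_*(1)$, decreasing pointwise to zero as $\ell\to\infty$, such that for $T\le T_0$,*
$$\int\mathbb P(\ell<D<\infty)\,dx'\le\eta\,q_*(1)+\omega_\ell(r).$$

*Proof.* The event $\{D\le\ell\}$ is increasing. By (H) the left side is therefore at most
$$\eta q_*(1)+\int\mathbb P^{\lambda_0}(\ell<D<\infty)\,dx'.$$
At intensity $\lambda_0$, let $D^*$ be the supremum of the finite values that $D$ takes as $T$ ranges over $[r,\infty)$, with $\sup\emptyset=0$. The distance $D$ is nonincreasing in $T$, and the component of $\mathbf x$ in $G[1,T]$ has finite expected size for each finite $T$. Hence $D^*<\infty$ almost surely. By dominated convergence, $\omega_\ell(r)=\int\mathbb P^{\lambda_0}(D^*>\ell)\,dx'$ has the required properties. ∎

### 5.2. Slow steps are rare

A *ladder* is a geodesic of $G[1,T]$ whose last vertex is its oldest. Its *records* $\mathbf x_i=(x_i,t_i)$, $0\le i\le n$, are the vertices that are older than all their predecessors. In particular $\mathbf x_0$ is the first vertex. The subpath from $\mathbf x_{i-1}$ to $\mathbf x_i$ is the $i$th *step*. It is *slow* if it has more than $\ell$ edges. A vertex is *$(N,k)$-bad* if it starts a ladder with at least $N$ steps, or with at least $7k$ slow steps.

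**Proposition 10.** *There is $\Gamma<\infty$ with the following property. For every $\varepsilon\in(0,1)$ there are $\ell$, $k_0$ and $\eta$ such that, under (H) and for $k\ge k_0$ and $N\ge1$, the expected number of $(N,k)$-bad vertices per unit volume is at most*
$$3\lambda T^{\Gamma+1}(2^{-N}+\varepsilon^k).$$

*Proof.* **Coordinates.** We bound the expected number of sequences of records. Given $\mathbf x_0$, describe such a sequence by
$$\xi_i=(y_i,r_i),\qquad y_i=t_i^{1/d}(x_{i-1}-x_i),\qquad r_i=t_{i-1}/t_i>1.$$
Then $d\mathbf x_i=dy_i\,dr_i/r_i$ and $\prod r_i\le T$. With $\nu(d\xi)=\lambda r^{-\Gamma-1}dy\,dr$ we get
$$\lambda^n\,d\mathbf x_1\cdots d\mathbf x_n\le T^\Gamma\,\nu(d\xi_1)\cdots\nu(d\xi_n).$$
Integration over $\mathbf x_0\in[0,1]^d\times[1,T]$ gives a further factor $\lambda T$. All integrands below are understood to vanish if some $t_i<1$.

Let $f_i=P_{t_i,T}(\mathbf x_i,\mathbf x_{i-1})=P_{1,T/t_i}((0,1),(y_i,r_i))$. By BK, the probability that $\mathbf x_0,\dots,\mathbf x_n$ are the records of a ladder is at most $\prod f_i$. Put $\vartheta=\alpha/(8d)$. Lemmas 6 and 7(a), with Hölder's inequality on dyadic annuli, give
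$$\int_{|y_i|\ge a}f_i^{1-\vartheta}\,dy_i\le C(1+a)^{-\alpha/4}\qquad\text{for }a\ge0.$$
Call the index $i$ *regular* if $|y_i|\le R$ and $1+1/R\le r_i\le R$. We fix $\Gamma$, independently of $\varepsilon$, and then an integer $R\ge2$, such that for all $\mathbf x_{i-1}$,
$$\int f_i^{1-\vartheta}\,\nu(d\xi_i)\le\frac14,\qquad\int1\{i\text{ is not regular}\}\,f_i^{1-\vartheta}\,\nu(d\xi_i)\le\frac\varepsilon4.\tag{10}$$

**Domains.** Call $i$ *good* if $i\ge2$, both $i-1$ and $i$ are regular, and $t_i\ge2$. For good $i$ put
$$A_i=B(x_{i-2},R't_i^{-1/d}),\qquad\Omega_i=A_i\setminus\bigcup\{A_j\colon j\text{ good},\ t_j\ge Mt_i\}.$$
Since $M>R$, only indices $j\le i-2$ occur in the union. So $\Omega_i$ is determined by $\mathbf x_0,\dots,\mathbf x_{i-2}$ and $t_i$. If $i,j$ are good and $t_j\ge Mt_i$, then $\Omega_i$ and $\Omega_j$ are disjoint.

The birth times of distinct regular indices differ by a factor of at least $1+1/R$. Therefore, if we translate and scale so that $x_{i-2}=0$ and $t_i=1$, the set $\Omega_i$ becomes an $(R,R',M)$-domain. In these coordinates $x_{i-1},x_i\in U$ and $dy_{i-1}\,dy_i=r_i\,dx_{i-1}\,dx_i$. The role of $T$ is played by $T/t_i\le T_0$.

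Consider the graph $G[t_i,T]$ with only $\mathbf x_{i-1}$ and $\mathbf x_i$ added. Let $e_i$ be the probability that their backbone is not contained in $\Omega_i$. Let $p_i$ be the probability of the event $E_i=\{\ell<D^{\Omega_i}<\infty\}$. By Lemma 8(a) we can fix $R'$ and $M$ such that
$$\iint1\{i\text{ is good}\}\,e_i\,\nu(d\xi_{i-1})\,\nu(d\xi_i)\le\varepsilon/16.\tag{11}$$
Fix an integer $m\ge2$ with $(1+1/R)^m\ge M$. By Lemmas 8(b) and 9, the integral in (11) with $p_i$ in place of $e_i$ is at most
$$C_R\Big(\varepsilon'+C'\eta+C'\int_1^R\omega_\ell(r)\,dr\Big).$$
The regular values of $\xi$ have finite $\nu$-measure. Using Hölder's inequality, we can therefore choose first $\varepsilon'$, and then $\eta$ and $\ell$, such that
$$\iint1\{i\text{ is good}\}\,p_i^\vartheta\,\nu(d\xi_{i-1})\,\nu(d\xi_i)\le\varepsilon^m/16.\tag{12}$$
Both (11) and (12) hold uniformly in $\mathbf x_0,\dots,\mathbf x_{i-2}$.

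**Three cases.** Let $k\ge k_0:=R+1$, and consider a ladder with $n$ steps of which at least $7k$ are slow. We claim that there is a set $S\subset\{1,\dots,n\}$ of one of the following kinds.

1. $S$ consists of $k$ indices that are not regular.
2. $S$ consists of $k$ good indices, no two consecutive, and step $i$ is not contained in $\Omega_i$ for $i\in S$.
3. $S$ consists of at least $k/m$ good indices, no two consecutive. The sets $\Omega_i$, $i\in S$, are disjoint, and step $i$ is slow and contained in $\Omega_i$ for $i\in S$.

Indeed, at most $R$ regular indices have $t_i<2$. If case 1 fails, at most $3k$ indices are not good, so at least $4k$ good steps are slow. If $2k$ of these leave their domains, we take every second one. Otherwise $2k$ of them are contained in their domains, and we take every $m$th one.

Fix $S$ and $\mathbf x_0,\dots,\mathbf x_n$. By BK, the probability of case 1 is at most $\prod f_i$, and that of case 2 is at most $\prod_{i\notin S}f_i\prod_{i\in S}e_i$. In case 3 the events $E_i$, $i\in S$, occur, because steps are geodesics. They depend on disjoint sets of vertices and are therefore independent. The probability of case 3 is thus at most
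$$\min\Big\{\prod_{i=1}^nf_i,\ \prod_{i\in S}p_i\Big\}\le\prod_{i=1}^nf_i^{1-\vartheta}\prod_{i\in S}p_i^\vartheta.$$

Now integrate over $\xi_n,\dots,\xi_1$ in this order, using $f_i\le f_i^{1-\vartheta}\le1$. In cases 2 and 3 integrate jointly over $(\xi_{i-1},\xi_i)$ for $i\in S$. By (10), (11) and (12), each case gives at most $4^{-n}\varepsilon^k$. There are at most $2^n$ choices of $S$, so the sum over $n\ge1$ and over the three cases is at most $3\varepsilon^k$. By (10), ladders with at least $N$ steps contribute at most $\sum_{n\ge N}4^{-n}\le2^{-N}$. ∎

### 5.3. Geodesics are short

**Lemma 11.** *A geodesic without $(N,k)$-bad vertices has at most $2^{14k}(1+2N\ell)$ vertices.*

*Proof.* Remove the oldest vertex, keep the larger of the two remaining subpaths and discard the other. Repeat until a single vertex $\mathbf z$ is left. Each removed vertex is a record of one of the two maximal ladders that run from $\mathbf z$ along the geodesic. So there are fewer than $2N$ rounds.

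Apart from the outermost one on each side, the discarded subpaths are the interiors of distinct steps of these ladders. Hence at most $14k$ of them have $\ell$ or more vertices. Undoing such a round changes the number $s$ of vertices to at most $2s+1$. Undoing any other round changes it to at most $s+\ell$. ∎

*Proof of Theorem 4.* Fix $K$ and write $\Theta=1/(\lambda-\lambda_0)$. Put
$$a=\Theta^{2(K+1)/\alpha},\qquad k=\lceil\tfrac1{40}\log\Theta\rceil,\qquad N=\lceil\log^2\Theta\rceil.$$
Choose $\varepsilon$, independently of $\Theta$, so small that for large $\Theta$,
$$a^{2d}\,\Theta^{K(\Gamma+1)}(2^{-N}+\varepsilon^k)\le\Theta^{-K-1}.$$
Take $\ell$, $k_0$ and $\eta$ from Proposition 10. For large $\Theta$ we have $k\ge k_0$ and $2^{14k}(1+2N\ell)<\sqrt\Theta-1$.

Assume (H), and let $1\le r\le T\le\min\{(1+\kappa)T_0,\Theta^K\}$. We use the notation of Section 5.1. Suppose that $\sqrt\Theta<D<\infty$ and $\mathcal B\subset B(x,a)$. Then $x'\in B(x,a)$. The inner vertices of a shortest path form a geodesic of $G[1,T]$, so by Lemma 11 there is a bad vertex with position in $B(x,a)$. Lemma 7(a) and Proposition 10 give
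$$\int\mathbb P(\sqrt\Theta<D<\infty)\,dx'\le Ca^{-\alpha/2}+Ca^{2d}T^{\Gamma+1}(2^{-N}+\varepsilon^k)\le C\Theta^{-K-1}.$$

A path with at most $\sqrt\Theta$ edges survives thinning to intensity $\lambda_0$ with probability at least $(\lambda_0/\lambda)^{\sqrt\Theta}$. Hence
$$q^\lambda_T(r)\le(\lambda/\lambda_0)^{\sqrt\Theta}\,q_T^{\lambda_0}(r)+C\Theta^{-K-1}.$$
The direct edge shows that $q_T^{\lambda_0}(r)\ge r^{\gamma-1}\ge\Theta^{-K}$. So the right side is at most $(1+\eta)q_T^{\lambda_0}(r)$ once $\Theta$ exceeds a constant that does not depend on $T_0$. By induction, (H) holds with $T_0=\Theta^K$.

Finally let $T=\Theta^K$. By scaling, $\theta(\lambda)$ is the probability that $(0,t)$ lies in an infinite component of $G[0,T]$, averaged over $t\in(0,T]$. For $t\ge1$, the component of $(0,t)$ in $G[1,T]$ has finite expected size. Its component in $G[0,T]$ can therefore be infinite only if the former is adjacent to a vertex born before time $1$. By Lemma 17 this has probability at most
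$$\lambda\int_0^1q_{1,T}(s,t)\,ds\le Cq_T(t)\le2Cq_*(t).$$
Thus $\theta(\lambda)\le T^{-1}+CT^{-1}\int_1^Tq_*(t)\,dt\le C\Theta^{-K(1-\rho)}$. Since $\rho<1$ and $K$ is arbitrary, the theorem follows. ∎

## 6. Proof of the critical bound

In this section we prove Proposition 5. We use the following consequence of scaling. If, for some finite $T$ and $c>0$, the restriction of $G[0,T]$ to a cube of volume $V$ has a component with at least $cV$ vertices with probability tending to one, then the network has a giant component.

### 6.1. The case $\gamma\ge\frac12$

Assume (a). Then $\rho=\delta(1-\gamma)>\gamma$, so (5) holds. The *weight* $W$ of a set of vertices is the sum of $t^{-\rho}$ over their birth times $t$. Let
$$Z(V,s)=\sum_{\mathcal K}W(\mathcal K)^2,$$
where $\mathcal K$ runs over the components of the restriction of $G[s,\infty)$ to a cube of volume $V$. Put $Z=Z(1,1)$. This sum increases when vertices or edges are added, and by scaling
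$$Z(V,s)\overset{\mathrm{law}}=V^{2\rho}Z(1,sV).\tag{13}$$

**Lemma 12.** *We have $0<\lambda_c<\infty$, and $\mathbb P(Z<\infty)>0$ at $\lambda=\lambda_c$.*

*Proof.* For $\gamma<\delta/(1+\delta)$, the graph $G^\infty$ has a positive critical probability for bond percolation by [15, Theorem 1.1], and hence also for site percolation. So $\lambda_c>0$ by (3).

We next give a sufficient condition for a giant component, with constants that are uniform in $\lambda\ge\min\{1,\lambda_c/2\}$. Fix $\varepsilon>0$ with $\rho+2\delta\varepsilon<1$ and put $\rho'=\rho+\delta\varepsilon$. In a cube of volume $V\ge1$, consider a vertex born before time $V^{\varepsilon-1}$ and a set of vertices of weight $W$ born after time $1$. By the lower bound on $\varphi$, they are adjacent with probability at least
$$1-\exp(-cWV^{-\rho'}).\tag{14}$$

A *$k$-cube* is a dyadic cube of volume $V_k=2^{dk}$. Its *hub* is its oldest vertex born in $(V_{k+1}^{\varepsilon-1},V_k^{\varepsilon-1}]$. The hub exists with probability at least $1-\exp(-cV_k^\varepsilon)$. Fix a large $k_0$. Call a $k_0$-cube *successful* if it has a hub, and the components of $G[1,T]$ within the cube that are adjacent to the hub have total weight larger than $V_{k_0}$.

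Suppose that, for some finite $T$, success has probability at least $\frac12$. To each $k$-cube, $k\ge k_0$, we assign a connected family of successful $k_0$-cubes, of total volume $X_k$. The family of a $k_0$-cube is the cube itself if it is successful, and empty otherwise. The family of a $(k+1)$-cube is the union of those families of its $2^d$ subcubes whose components are adjacent to its hub. The edges of this hub have not been used before, so (14) gives
$$\frac{\mathbb EX_{k+1}}{V_{k+1}}\ge\frac{\mathbb EX_k}{V_k}-CV_k^{\rho'-1}-\exp(-cV_k^\varepsilon).$$
If $k_0$ is large, then $\mathbb EX_k\ge V_k/4$ for all $k\ge k_0$, and so $\mathbb P(X_k\ge V_k/8)\ge\frac18$.

Given a cube of large volume $V$, let $k$ be maximal with $V_k\le V^{1-\varepsilon}$. With probability tending to one, a tenth of its $k$-cubes have $X_k\ge V_k/8$, and it contains a vertex born before time $V^{\varepsilon-1}$. By (14), with probability tending to one, this vertex is adjacent to all these families. So there is a giant component.

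The condition holds for $T=2$ and large $\lambda$, and hence $\lambda_c<\infty$.

Now suppose that $Z=\infty$ almost surely at $\lambda_c$. Then also $Z(V_{k_0},1)=\infty$. The components $\mathcal K$ in a $k_0$-cube are adjacent to its hub independently, with probabilities at least $1-e^{-cW(\mathcal K)}$. Either one of them has infinite weight, or $\sum(W(\mathcal K)\wedge1)^2=\infty$. In both cases the adjacent components have infinite total weight almost surely. So for $T=\infty$ success has probability at least $\frac34$. Success is witnessed by a finite subgraph, so its probability exceeds $\frac12$ for some finite $T$ and some $\lambda<\lambda_c$. This contradicts the definition of $\lambda_c$. ∎

For the rest of this subsection let $\lambda=\lambda_c$.

**Lemma 13.** *We have $\mathbb EZ(V,1)<\infty$ for $V\ge1$, and $\mathbb EZ(V,1)=o(V^{2\rho})$ as $V\to\infty$.*

*Proof.* Choose $y_0$ with $\mathbb P(Z\le y_0)>0$. A cube of volume $V=n^d$ contains $V$ independent unit cubes. By (13),
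$$\mathbb P(Z\le y_0V^{2\rho})^V\ge\mathbb P\big(Z(V,1)\le y_0V^{2\rho}\big)\ge\mathbb P(Z\le y_0).$$
Hence $\mathbb P(Z\ge y)\le Cy^{-1/(2\rho)}$, and in particular $\mathbb EZ^{1/2}<\infty$. If $W^*$ is the supremum of the weights of the components in $Z$, then $\mathbb P(W^*\ge m)\le Cm^{-1/\rho}$. We now improve this tail.

Add a vertex $\mathbf v=(v,t)$, $t\ge1$, to the unit cube. Let $p(\mathbf v,m)$ be the probability that it is connected, within the cube and within $G[1,\infty)$, to Poisson vertices of total weight at least $m$. Let $Z'=Z(3^d,\frac12)$ refer to the concentric cube of side $3$. By (13), $\mathbb EZ'^{1/2}<\infty$.

Let $N_0$ be the number of vertices in the unit cube born in $[\frac12,t]$. Let $N_1$ count those among them whose component in $Z'$ has weight at least $m$. Translation invariance and monotonicity in the birth time give $\mathbb EN_1\ge\lambda(t-\frac12)p(\mathbf v,m)$. Moreover
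$$N_1\le\min\{N_0,\,t^\rho Z'/m\}\le N_0^{3/4}(t^\rho Z'/m)^{1/4}.$$
By the Cauchy–Schwarz inequality, $p(\mathbf v,m)\le C(t^{\rho-1}/m)^{1/4}$.

Fix an integer $j>4/(1-\rho)$. Lemma 18 and BK show that, for $m\ge1$,
$$\mathbb P(W^*>3jm)\le\mathbb P(W^*\ge m)^2+\lambda\int p(\mathbf v,m)^j\,d\mathbf v\le Cm^{-2/\rho}+Cm^{-j/4}.$$
Both exponents exceed $2$. By BK, the expected number of components of weight larger than $m$ is at most $\sum_{n\ge1}\mathbb P(W^*>m)^n$. So for a large constant $m_0$, the components of weight larger than $m_0$ make an integrable contribution to $Z$.

Choose $y$ with $\mathbb P(Z>y)\le\frac12$. If the remaining components contribute more than $n(y+m_0^2)$, they contain $n$ disjoint witnesses of $\{Z>y\}$. By BK this has probability at most $2^{-n}$. Hence $\mathbb EZ<\infty$.

Finally, $Z(1,V)\le\sum_{\mathcal K}W(\mathcal K\cap G[V,\infty))^2$, where the sum is over the components in $Z$. By dominated convergence $\mathbb EZ(1,V)\to0$, and (13) completes the proof. ∎

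*Proof of Proposition 5 in case (a).* It remains to prove (6). Fix $n$ and $2\le T<\infty$. Let $\Xi(t)$ be the expected weight of the vertices within graph distance $n$ of an added vertex $(0,t)$ in $G[1,T]$. Let $\Xi_r(t)$ be the expected weight of the component of $(0,t)$ in the restriction of $G[1,\infty)$ to $B(0,r)$. Both include the vertex itself. Put
$$\Sigma=\int_1^T\Xi(t)t^{-\rho}dt<\infty,\qquad S(r)=\int_1^\infty\Xi_r(t)t^{-\rho}dt.$$
Since $\lambda r^dS(r)\le\mathbb EZ((3r)^d,1)$, Lemma 13 gives $S(r)=o(r^\alpha)$.

The functions $\Xi$ and $\Xi_r$ are nonincreasing. Their values at $1$ and $2$ are comparable, because $\varphi(u)\le C\varphi(2u)$. Hence, for $1\le t\le T$,
$$\Xi(t)\le C\Sigma\,t^{\rho-1},\qquad\Xi_r(t)\le CS(r)\,t^{\rho-1}.\tag{15}$$
Write $\mathcal K_r(s)$ for the component of $(0,s)$ within $B(0,r)$. Exchanging the roles of the two ends of a path shows that, for $F\ge0$,
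$$\int_1^\infty s^{-\rho}\,\mathbb E\sum_{(u,t)\in\mathcal K_r(s)}F(t)\,ds\le\int_1^\infty\Xi_{2r}(t)F(t)\,dt.\tag{16}$$

Let $r\ge1$ and choose $r'$ uniformly in $[r,2r]$. Paths contained in $B(0,2r)$ contribute at most $S(2r)$ to $\Sigma$. For any other path, consider its first edge that crosses $B(0,r')$.

If this edge is $1$-short, cut the path at its older endvertex $(u,t)$. The first part is contained in $B(0,3r)$, and $\big||u|-r'\big|\le t^{-1/d}$, which has probability at most $2t^{-1/d}/r$. By BK, (15), (16) and (5), these paths contribute at most
$$\frac2r\int_1^T\Xi_{6r}(t)\,t^{-1/d}\,\Xi(t)\,dt\le\frac Cr\,S(6r)\,\Sigma.$$

If the edge is $1$-long, cut the path at the edge. An edge of length $|x|$ crosses $B(0,r')$ with probability at most $1\wedge|x|/r$. By BK, (7) and (16), these paths contribute at most
$$CS(4r)\,\Sigma\int|x|^{-d-\alpha}(1\wedge|x|/r)\,dx\le Cr^{-\alpha}S(4r)\,\Sigma.$$

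Altogether $\Sigma\le S(2r)+Cr^{-\alpha}S(6r)\Sigma$. For a large $r$, independent of $n$ and $T$, we obtain $\Sigma\le2S(2r)$. By (15), $\Xi(1)$ stays bounded as $n,T\to\infty$. Its limit is $1+\lambda\int_1^\infty q_\infty(t)t^{-\rho}dt$, which proves (6). ∎

### 6.2. The case $\gamma<\frac12$

Assume (b) and put $\beta=\frac12-\gamma$. We may decrease $\delta$ in (1), so we assume $\delta<1+1/d$. Then $\rho=\delta/2$ satisfies (5). Fix $\varepsilon\in(0,\frac12)$ so small that
$$\rho_0:=\gamma+(\tfrac\beta2+\varepsilon)(2+2\varepsilon)\quad\text{satisfies}\quad\tfrac12<\rho_0<\min\{\rho,\tfrac23,1-\gamma\}.$$
No constant in this subsection depends on $L$ or $T$. We study the weighted susceptibility
$$\chi(T)=\lambda\int_1^Tt^{2\gamma-2}dt+\lambda^2\int_1^T\!\!\int_1^Tq_{1,T}(s,t)(st)^{\gamma-1}ds\,dt,$$
which is nondecreasing in $T$ and $\lambda$.

**Lemma 14.** *If $\lambda\le\frac\beta2+\varepsilon$ and $\chi(T)\le1+2\varepsilon$, then $q_{1,T}(s,t)\le C(st)^{\rho_0-1}$ for all $s,t\in[1,T]$.*

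*Proof.* For $1\le s\le t\le T$ put
$$w_s(t)=t^{\gamma-1}+\lambda\int_s^Tq_{s,T}(u,t)u^{\gamma-1}du.$$
A union bound over the first edge gives $q_{s,T}(s,t)\le s^{-\gamma}w_s(t)$. With (4) this yields
$$w_s(s)\le s^{\gamma-1}(1+\chi(T/s))\le(2+2\varepsilon)s^{\gamma-1}.$$
In particular $w_s(t)\le w_1(1)<\infty$. Cutting paths at their oldest vertex and using BK,
$$w_s(t)\le w_t(t)+\lambda\int_s^tq_{r,T}(r,t)\,w_r(r)\,dr\le3t^{\gamma-1}+(\rho_0-\gamma)\int_s^tw_r(t)\frac{dr}r.$$
Gronwall's lemma gives $w_s(t)\le3t^{\gamma-1}(t/s)^{\rho_0-\gamma}$, so that $q_{s,T}(s,t)\le3s^{-\rho_0}t^{\rho_0-1}$. Cutting at the oldest vertex once more,
$$q_{1,T}(s,t)\le q_{s,T}(s,t)+\lambda\int_1^sq_{r,T}(r,s)\,q_{r,T}(r,t)\,dr\le C(st)^{\rho_0-1},$$
because $\rho_0>\frac12$. ∎

We need two known results.

**(F1)** For all $c,B>0$ there is $c'>0$ with the following property. Consider random graphs on $N$ nodes with independent edges of probability at most $B/N$, whose matrix of edge probabilities has an eigenvalue at least $1+c$. They have a component with at least $c'N$ nodes, with probability tending to one uniformly as $N\to\infty$. This is [5, Theorem 1(b)], applied along convergent subsequences as in the proof of [5, Theorem 2].

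**(F2)** For $d\ge2$, independent site percolation on $\{1,\dots,n\}^d$ with parameter close enough to one has a component with at least $n^d/2$ sites, with probability tending to one [9]. The same follows for site-bond percolation, by splitting each bond into two independent halves and attaching them to its endpoints.

**Lemma 15.** *There are $\varepsilon_1>0$ and $L_0$ such that, for $L\ge L_0$, the network has a giant component in each of the following cases:*

*(i) $\lambda=\frac\beta2+\varepsilon$;*

*(ii) $\frac\beta2-\varepsilon_1\le\lambda\le\frac\beta2+\varepsilon$, and $1+\varepsilon\le\chi(T)\le1+2\varepsilon$ for some finite $T$.*

*Proof.* In case (i) take $T=1$. Write $\chi=\chi(T)$. Lemma 14 applies in both cases.

**A test function.** Let $u(x)=1-x/X$ on $[0,X]$ and $u=0$ elsewhere. Put $h(s)=s^{-1/2}u(-\log s)$ and
$$H=\int h(s)s^{-\gamma}ds,\qquad I=\iint\frac{h(s)h(t)}{g(s,t)}\,ds\,dt=\iint e^{-\beta|x-y|}u(x)u(y)\,dx\,dy.$$
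As $X\to\infty$ we have $H\to1/\beta$, $I\to\infty$, and
$$\int h^2-\frac\beta2I=\frac\beta4\iint e^{-\beta|x-y|}(u(x)-u(y))^2\,dx\,dy\to\frac1{2\beta}.$$
So we can fix $X$, and then $\varepsilon_1\in(0,\beta/4)$ and $c_0>0$, such that in both cases
$$\lambda I+\lambda\chi H^2-\int h^2\ge c_0.\tag{17}$$

**Young components.** Fix a small $\varepsilon_2>0$. We will choose $m$, $b$, $n$ and $L_0$ large, in this order. Let $Q$ be a cube of side $bL^{1/d}$. A *port* is a vertex of $G[1,T]$ in $Q$ that is born before time $m$ and has distance at least $\sqrt b\,L^{1/d}$ from $\partial Q$. For a component $\mathcal K$ of the restriction of $G[1,T]$ to $Q$, let $N(\mathcal K)$ be its number of ports, and $v(\mathcal K)$ the sum of $t^{\gamma-1}$ over their birth times. Put
$$Y=\sum_{\mathcal K}v(\mathcal K)^2,\qquad Y'=\sum_{\mathcal K}v(\mathcal K)^2\,1\{N(\mathcal K)\le n\}.$$

By Lemma 14 and $\gamma+\rho_0<1$, birth times beyond $m$ contribute arbitrarily little to $\chi$ if $m$ is large. All edges satisfy $J\le CL^{\delta-1}(st)^{-\rho}|x-y|^{-d-\alpha}$. Repeat the proof of Lemma 7(a), treating all edges as long, with $\psi(L^{-1/d}\,\cdot)$ in place of $\psi$ and Lemma 14 in place of Lemma 6. The powers of $L$ cancel. For any two birth times in $[1,T]$ we obtain
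$$\int\mathbb P\big(\mathcal B\not\subset B(x,aL^{1/d})\big)\,dx'\le Ca^{-\alpha/2}.$$
We can therefore fix $m$ and $b$ such that $(\chi-\varepsilon_2)|Q|\le\mathbb EY\le\chi|Q|$.

Any three ports in one component are joined by disjoint, possibly trivial, paths to a common vertex. As in the tree-graph bound of [2], BK and Lemma 14 give
$$\mathbb E\sum_{\mathcal K}N(\mathcal K)^3\le C_m|Q|\int_1^\infty t^{3\rho_0-3}dt\le C_m|Q|.$$
Hence $\mathbb E(Y-Y')\le C_m|Q|/n$. Applying BK to pairs of distinct components gives $\mathbb EY'^2\le(\mathbb EY)^2+n^2\mathbb EY$. So the variance of $Y'$ is at most $C_m|Q|^2/n+Cn^2|Q|$. For large $n$ and $L$, the event $\{Y'\ge(\chi-2\varepsilon_2)|Q|\}$ therefore has probability as close to one as we wish.

**A large component in one cube.** Call the vertices in $Q\times[e^{-X},1)$ *old*. They are independent of the young components. If $b$ was chosen large enough, the following hold with probability tending to one as $L\to\infty$, where sums run over old vertices $\mathbf x=(x,s)$ and $\mathbf y=(y,s')$:

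- the number of old vertices lies between $cL$ and $CL$, and there are at most $CL$ ports;
- $\sum h(s)^2\le(1+\varepsilon_2)\lambda|Q|\int h^2$;
- $\sum_{\mathbf x\ne\mathbf y}h(s)h(s')J(\mathbf x,\mathbf y)\ge(1-\varepsilon_2)\lambda^2|Q|I$;
- $\sum h(s)J(\mathbf x,\mathbf u)\ge(1-\varepsilon_2)\lambda Ht^{\gamma-1}$ for every port $\mathbf u$, where $t$ is its birth time.

Indeed, the quantities in the first three items have variance $O(L)$. The sums in the last item are Poisson sums with terms of size $O(1/L)$, so each fails with probability at most $e^{-cL}$.

Form a graph whose nodes are the old vertices and the components with $1\le N(\mathcal K)\le n$. Old vertices are joined as in $G$, and an old vertex is joined to $\mathcal K$ if it is adjacent to a port of $\mathcal K$. Given the vertices and $G[1,T]$, these edges are independent. Their matrix of probabilities $\mathsf M$ has entries at most $n/L$, and $\mathsf M(\mathbf x,\mathcal K)$ is at least $1-n/L$ times the sum of $J(\mathbf x,\mathbf u)$ over the ports of $\mathcal K$.

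Put $f(\mathbf x)=h(s)$ and $f(\mathcal K)=\lambda Hv(\mathcal K)$. On the events above, and for large $L$,
$$\langle f,\mathsf Mf\rangle-\langle f,f\rangle\ge\lambda|Q|\Big(\lambda I+\lambda\chi H^2-\int h^2-C\varepsilon_2\Big),$$
where $C$ depends only on $\gamma$ and $X$. By (17) this is at least $\lambda|Q|c_0/2$ if $\varepsilon_2$ is small. Since $\langle f,f\rangle=O(L)$, the matrix $\mathsf M$ has an eigenvalue at least $1+c$. By (F1), with probability as close to one as we wish, the restriction of $G[0,T]$ to $Q$ has a component with at least $c'L$ vertices born before time $m$.

**Joining the cubes.** Tile space with translates of $Q$. The events just described are independent for different cubes. Two vertices in neighbouring cubes, both born before time $m$, are joined with probability at least $\varphi_0(Cmb^d)/L$, and these edges have not been used. So large components of neighbouring cubes are adjacent with probability at least $1-e^{-cL}$, independently for different pairs of cubes. By (F2) there is a giant component. ∎

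*Proof of Proposition 5 in case (b).* We have $\int_0^1t^{-1/2}g(s,t)^{-1}dt\le\frac2\beta s^{-1/2}$. So the expected number of self-avoiding paths of length $n$ from $(0,s)$ in $G^\infty$ is at most $(2\lambda/\beta)^ns^{-1/2}$. Together with (3) and Lemma 15(i), this gives $\frac\beta2\le\lambda_c\le\frac\beta2+\varepsilon$.

Let $\lambda=\lambda_c$. No finite $T$ has $\chi(T)\in(1+\varepsilon,1+2\varepsilon]$. Otherwise, by monotone convergence, Lemma 15(ii) would apply at some $\lambda<\lambda_c$.

We check that $\chi$ cannot jump over this interval. Suppose that $\chi(T)\le1+\varepsilon$, and let $a=1+\kappa\le2$. Lemma 14, (4) and Lemma 17 give $q_{a,aT}(s,t)\le C(st)^{\rho_0-1}$ for all $s,t\in[1,aT]$. Cut paths at their vertices born in $[1,a)$. For small $\kappa$, BK gives
$$q_{1,aT}(s,t)\le q_{a,aT}(s,t)+C\kappa(st)^{\rho_0-1}.$$
Integrating and using (4), we get $\chi(aT)\le a^{2\gamma-1}\chi(T)+C\kappa$. For a fixed small $\kappa$ this is at most $1+2\varepsilon$, and hence at most $1+\varepsilon$.

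Since $\chi(1)=0$, it follows that $\chi(T)\le1+\varepsilon$ for all $T$. Lemma 14 now gives $q_\infty(t)\le Ct^{\rho_0-1}$, and (6) holds because $\rho_0<\rho$. ∎

## 7. Appendix: Auxiliary lemmas

We first record the form of the BK inequality that we use; see [4, 17] for such inequalities on Poisson spaces. Add finitely many deterministic vertices to $G$. A *subgraph event* states that the graph contains a finite subgraph from a given measurable family. Such a subgraph is a *witness*.

**Lemma 16.** *The probability that subgraph events $E_1,\dots,E_n$ have witnesses, no two of which share an edge or a Poisson vertex, is at most $\prod\mathbb P(E_i)$.*

*Proof.* By monotone convergence we may work in a bounded window. There the Poisson process is the limit in total variation of $N$ independent uniform points, each retained with a probability of order $1/N$. Describe the graph by one variable for each point and one uniform variable for each pair of vertices. Disjoint witnesses are certified by disjoint sets of variables. The claim follows from the van den Berg–Kesten–Reimer inequality for general product spaces [3]. ∎

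**Lemma 17.** *For $s'\le s$ we have $q_{a,b}(s',t)\le3^d(s/s')\,q_{a,b}(s,t)$. If $s\le a\wedge t$, the factor $s/s'$ can be replaced by $(s/s')^\gamma$.*

*Proof.* Condition on the component $\{(u_i,t_i)\}$ of $(0,t)$ in $G[a,b]$. Let $R_i\ge0$ be independent, with $\mathbb P(R_i>r)=\varphi(r)$ for almost all $r$. Then $q_{a,b}(s,t)$ is the expected volume of
$$\bigcup_iB\big(u_i,(R_i/g(s,t_i))^{1/d}\big).$$
Replacing $s$ by $s'$ multiplies each radius by at most $c=(s/s')^{1/d}$, or by $c=(s/s')^{\gamma/d}$ in the second case. By Vitali's argument, any finite family of the balls has a disjoint subfamily such that every ball meets a selected ball at least as large. The dilated balls are covered by the selected balls dilated by $3c$. So the volume of the union grows by a factor of at most $(3c)^d$. ∎

**Lemma 18.** *Let $m\ge1$ and $j\in\mathbb N$. Consider a finite tree with vertex weights in $[0,1]$ and total weight larger than $3jm$. Then it has two disjoint subtrees of weight at least $m$, or it has a vertex whose branches contain $j$ disjoint groups of weight at least $m$ each.*

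*Proof.* If the first alternative fails, exactly one side of each edge has weight at least $m$. Orient the edge towards that side. At a sink, all branches have weight less than $m$, and their total weight is at least $2jm$. Collect them greedily into groups of weight in $[m,2m)$. ∎
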